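\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\la}{\lessapprox}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Oi}{O(\beta^\infty)}

\begin{document}
\title{The kinetic limit of energy transport in the FPU-$\beta$ chain under weak tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study equilibrium time correlations of the Hamiltonian FPU-$\beta$ chain for small $\beta$. The chain is held under a tension as weak as a power of $\ln(1/\beta)$, which leaves no trace in the limit. We prove that, for all times of order $\beta^{-2}$, the correlations of the phonon energies follow the linearized phonon Boltzmann equation. In particular, the energy current correlation converges to the function in the kinetic conjecture of Lukkarinen and Spohn, which decays as $t^{-3/5}$. No noise is added to the dynamics. The tension couples the phonons to long sound waves, which arrive along the light cone and erase the memory of earlier collisions.
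\end{abstract}

\section{Introduction and physical background}

The $\beta$-chain of Fermi, Pasta, and Ulam \cite{FPU} consists of unit masses joined by springs with potential $U(r)=\frac18r^2+\frac14\beta r^4$. The elongations $r_i$ and momenta $p_i$, $i\in\Z$, evolve by
\begin{equation}
\dot r_i=p_{i+1}-p_i,\qquad \dot p_i=U'(r_i)-U'(r_{i-1}).
\end{equation}
Thermal equilibrium is labelled by a temperature $T$ and a tension $P$. The pairs $(r_i,p_i)$ are then independent, with density proportional to $\exp[-(\frac12p^2+U(r)-Pr)/T]$, and we write $\E$ for the average. Heat transport is encoded in the correlation function
\begin{equation}
C_{\beta,P}(t)=\sum_{i\in\Z}\E\,[J_0(t)J_i(0)],\qquad J_i=-\tfrac12(p_i+p_{i+1})(U'(r_i)-P).
\end{equation}
Subtracting $P$ removes the energy flux due to a uniform motion of the chain.

For small $\beta$, energy is carried by phonons with dispersion relation $\omega(k)=|\sin(k/2)|$, $k\in I=[0,2\pi)$. They collide on the time scale $\beta^{-2}$. With $\Omega=\omega(x)+\omega(y)-\omega(z)-\omega(x+y-z)$, kinetic theory describes the collisions by the operator $\tilde L=\omega L\omega$ on $L^2(I)$, where
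\[
(Lf)(x)=\int_{I^2}\delta(\Omega)\,[f(x)+f(y)-f(z)-f(x+y-z)]\dd y\dd z .
\]
Denote the scalar product of $L^2(I)$ by $(\cdot,\cdot)$. Building on \cite{ALS}, Lukkarinen and Spohn \cite{LS} stated the following for $P=0$.

\medskip\noindent{\bf Kinetic conjecture:} {\it For all $T>0$ and $t\in\mathbb R$,}
\begin{equation}\label{conj}
\lim_{\beta\to0^+}C_{\beta,P}(\beta^{-2}t)=\frac{T^2}{2\pi}\Big(\omega',\,e^{-\pi^{-1}(12T)^2|t|\tilde L}\,\omega'\Big).
\end{equation}

They proved that the right hand side decays as $t^{-3/5}$, as Pereverzev \cite{Per} had predicted. The kinetic equation has been studied extensively since, including its fractional diffusion limit \cite{MM}; see the review \cite{GLM}. Its derivation from Newton's equations has remained open. In equilibrium, suitable combinations of mode energies are known to stay frozen up to times of about $\beta^{-1}$ \cite{MBC,GMMP}. For random initial data, Vassilev and Wu \cite{VW} derived the first order term of the kinetic equation up to times almost $\beta^{-4/3}$. They also discuss the obstruction to continuing diagram expansions further in one dimension. On these time scales only a vanishing fraction of the phonons has collided. The kinetic time has been reached for nonlinear Schr\"odinger equations in three or more dimensions \cite{LS11,DH}, and for harmonic lattices whose collisions are modelled by a noise \cite{BOS}.

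We prove (\ref{conj}) for all $t$, with one modification: $|P|$ must grow at least like a power of $\ln(1/\beta)$. The Hamiltonian and the limit are unchanged. By scaling, this is the chain with $\beta=1$ at a temperature $\theta\to0$, under a vanishing tension of size $\sqrt\theta\,|\ln\theta|^{C}$. As far as we know, no FPU chain had previously been followed to its kinetic time.

Expanded around its mean elongation, the potential acquires a cubic term with coefficient $a\sim\beta P$. This term is too small to affect the collision rate. However, it shifts the phase of a phonon whenever a long sound wave passes, and so randomizes phases on the time scale $a^{-2}\ll\beta^{-2}$. To turn this into a proof we have to settle two issues.
\begin{enumerate}
\item The sound waves belong to the same deterministic system, so they could be correlated with the phonons they meet. Here we use that sound is the fastest signal in the chain, up to a relative error tending to zero. A wave which is about to overtake a group of phonons is therefore independent of their entire past.
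\item The four phase shifts in a collision could cancel. An algebraic identity shows that they do not cancel anywhere on the surface of umklapp resonances.
\end{enumerate}
With these two facts, a resolvent expansion to second order suffices.

Several of our tools are borrowed. We test a single $L^2$ vector against explicit observables and exploit the invariance of the Gibbs measure, in the spirit of \cite{LS11,BGSS}. The norms are of the type introduced by Kato \cite{Kato} and Bourgain \cite{Bou}. Interactions with low frequencies are removed by a gauge transformation, as in \cite{Tao}. Propagation bounds for anharmonic chains go back at least to \cite{BCDM}. We do not know of an earlier use of the chain's own sound waves as an independent noise.

The argument needs the tension, so the case $P=0$ of the conjecture remains open. We also take $\beta\to0$ before $t\to\infty$. At fixed $\beta$, other exponents are expected at much longer times \cite{Sp}.

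\section{Main results}

Let $U'(\bar r)=P$ and $c=U''(\bar r)^{1/2}$. We merge the variables into one field,
\[
\phi_{2i}=T^{-1/2}p_i,\qquad \phi_{2i+1}=T^{-1/2}c\,(r_i-\bar r).
\]
A \emph{test function} is a finite real sum $f(k)=\sum_{m\ge0}f_m\cos(mk/2)$. Test functions are dense in $L^2(I)$. We set
\[
e_f(i)=\tfrac12\sum_m f_m\,(\phi_{2i}\phi_{2i+m}+\phi_{2i+1}\phi_{2i+1+m}).
\]
For the harmonic chain, $T\sum_ie_f(i)$ is the sum of the mode energies weighted by $f$.

\begin{theorem}\label{main}
There is a constant $C_0$ such that the following holds. Let $T>0$, and let $P=P(\beta)$ satisfy
\begin{equation}\label{hyp}
(\ln\beta^{-1})^{C_0}\le|P|\le\beta^{-o(1)}\qquad\text{as }\beta\to0^+.
\end{equation}
Then for all test functions $f,g$, locally uniformly in $t\in\mathbb R$,
\[
\lim_{\beta\to0^+}\sum_{i\in\Z}\operatorname{Cov}\big(e_f(i)(\beta^{-2}t),\,e_g(0)\big)=\frac1{2\pi}\Big(g,\,e^{-\pi^{-1}(12T)^2|t|\tilde L}f\Big).
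\]
Moreover, (\ref{conj}) holds, locally uniformly in $t$.
\end{theorem}

We need the following results of \cite{LS}. The operator $\tilde L$ is bounded and positive (Proposition 2.4). For Lipschitz $f$, and with $\tilde f=\omega f$,
\begin{equation}\label{LSform}
4(f,\tilde Lf)=\int_{U_-}\delta(\Omega)\,|\tilde f(x)+\tilde f(y)-\tilde f(z)-\tilde f(x+y-z)|^2\dd x\dd y\dd z,
\end{equation}
where $U_-\subset I^3$ is the umklapp region $x+y-z\notin(0,2\pi)$ (Proposition 3.1 and Lemma 3.4). Finally, $t^{3/5}(\omega',e^{-t\tilde L}\omega')$ has a finite positive limit as $t\to\infty$ (Corollary 2.6). The last fact becomes a statement about the Hamiltonian dynamics.

\begin{corollary}
Assume (\ref{hyp}). There is $c_T\in(0,\infty)$ such that
\begin{gather*}
\lim_{t\to\infty}\lim_{\beta\to0^+}t^{3/5}C_{\beta,P}(\beta^{-2}t)=c_T,\\
\lim_{\lambda\to0^+}\lim_{\beta\to0^+}\lambda^{2/5}\beta^2\int_0^\infty e^{-\lambda\beta^2t}C_{\beta,P}(t)\dd t=\Gamma(\tfrac25)\,c_T .
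\end{gather*}
The Drude weight $\lim_{\tau\to\infty}\tau^{-1}\int_0^\tau C_{\beta,P}(t)\dd t$ tends to zero with $\beta$.
\end{corollary}

The second limit follows from the first by dominated convergence. Since $C_{\beta,P}$ is positive definite, the Drude weight is at most $\lambda\beta^2\int_0^\infty e^{-\lambda\beta^2t}C_{\beta,P}\dd t$ for every $\lambda>0$, which gives the last claim.

The proof of Theorem \ref{main} occupies four sections. Section \ref{s3} writes the generator in Gaussian variables and gives an a priori bound on its resolvent. Section \ref{s4} solves the motion of phonons in the field of long sound waves. Section \ref{s5} proves the loss of memory, and Section \ref{s6} carries out the resolvent expansion. Two elementary lemmas are proved in the Appendix.

\section{The generator in Gaussian variables}\label{s3}

By symmetry we may take $P>0$. Put
\[
\Lambda=\ln\beta^{-1},\qquad a=3\beta\bar r\sqrt T/c^3,\qquad b=\beta T/c^4 .
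\]
Then $c\to\frac12$, $a/b\asymp P$, and $a=\beta^{1-o(1)}$. The variables $\phi_j$ with $j$ odd have the law $Z^{-1}e^{-V}$, where $V(\phi)=\frac12\phi^2+\frac13a\phi^3+\frac14b\phi^4$. We work on a ring of $n=2N\approx\beta^{-100}$ sites. By Lemma \ref{cone} below, this changes the correlations by $\Oi$, meaning less than any power of $\beta$.

For a sufficiently small absolute constant $\epsilon>0$ we use the scales
\[
\delta=\beta^{\epsilon^4},\qquad \sigma=\beta^{\epsilon^3},\qquad \mu_0=\beta^{\epsilon^2},\qquad \mu_1=\mu_0\delta^{-3},\qquad \ell=\beta^{-2+\epsilon}.
\]
Exponents $C$ in $\delta^{-C}$ and $\mu_0^{-C}$ do not depend on $\epsilon$. We write $X\lesssim Y$ for $X\le CY$, and $X\la Y$ for $X\le\Lambda^CY$. The latter exponent never depends on $C_0$. We choose $C_0$ last, so that the finitely many factors $\Lambda^Cb/a$ below tend to zero. A quantity is \emph{small} if it is $O(\beta^{\vartheta})$ for some $\vartheta>0$. In particular, $a$ times a small quantity is $o(b)$.

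Let $\Psi$ be the increasing map which carries the standard Gaussian to $Z^{-1}e^{-V}$. Define $y_j=\phi_j$ for even $j$, and $\Psi(y_j)=\phi_j$ for odd $j$. The $y_j$ are independent standard Gaussians. The function $A=1/\Psi'$ satisfies $yA-A'=V'(\Psi)$. With $(Du)_j=u_{j+1}-u_{j-1}$ and $\partial_j^*=y_j-\partial_j$, the Liouville operator is therefore
\begin{equation}\label{gen}
c\sum_{j\text{ odd}}\big[(D\partial)_j^*\,A(y_j)\,\partial_j-\partial_j^*\,A(y_j)\,(D\partial)_j\big].
\end{equation}

\begin{lemma}\label{CF}
In terms of the Hermite polynomials, $A=\sum_{m=0}^4A_mH_m+\rho$, where
\[
A_0=1+O(b),\quad A_1=\tfrac23a+O(a^2),\quad A_2=\tfrac34b+O(a^2),\quad A_3,A_4=O(a^2),
\]
and $|\rho|+|\rho'|\lesssim a^3(1+|y|)^C$. Also $|\Psi(y)-y|\lesssim a(1+|y|)^C$.
\end{lemma}

We change the unit of time by dividing (\ref{gen}) by $cA_0$. We call the result $\cL$, and keep the name $A_m$ for $A_m/A_0$. The time $\beta^{-2}t$ becomes $(128T^2+o(1))\,b^{-2}t$. The operator $\cL$ generates a unitary group for the scalar product $\ip uv=N^{-1}\E\,\bar uv$.

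\subsection*{Vertices}

A vector of degree $p$ is a Wick polynomial $\sum u(j_1,\dots,j_p):\!y_{j_1}\cdots y_{j_p}\!:$. We call the arguments of its kernel $u$ \emph{legs}, and their Fourier variables $\kappa\in\frac{2\pi}n\Z \bmod 2\pi$ \emph{momenta}. Integrals over momenta are normalized sums. A vector has \emph{low degree} if its degree is $\la1$ after an error $\Oi$ has been discarded. All estimates in this section are for such vectors.

The terms $A_mH_m$ and $\rho$ give $\cL=\cL_0+V_3+V_4+V_5+V_6+V_\rho$. The inequality $\|\sum\partial_j^*w_j\|^2\le\sum\|w_j\|^2+\sum\|\partial_iw_j\|^2$ and Lemma \ref{CF} show that $\|V_\rho\|\la a^3$. The operator $\cL_0$ multiplies a kernel by $-i\sum_lE(\kappa_l)$, where $E(\kappa)=2\sin\kappa$. Under $e^{s\cL_0}$ a leg moves with velocity $v(\kappa)=2\cos\kappa$.

A $p\to p'$ \emph{vertex} is a normal ordered operator which replaces $p\ge1$ legs by $p'\ge1$ legs. It changes the total momentum by $0$ (normal) or by $\pi$ (umklapp). Let $E_{\rm in}$, $E_{\rm out}$ be the sums of $E$ over its inputs and outputs, and $\Delta=E_{\rm out}-E_{\rm in}$. By (\ref{gen}), $V_{m+2}$ consists of the vertices with $p+p'=m+2$ and kernels
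\begin{equation}\label{kern}
\mp\frac i2\binom m{p-1}A_m\Big(\frac{E_{\rm in}}p+\frac{E_{\rm out}}{p'}\Big),
\end{equation}
the upper sign being the normal one. The words \emph{even} and \emph{odd} will refer to the reflection $y_j\mapsto y_{-j}$, which acts as $\kappa\mapsto-\kappa$. The generator and each of its parts are odd.

We use the norms $\|u\|_\pm=\|(a^2+|\cL_0|)^{\pm1/2}u\|$. For a vertex $X$ with kernel $k$, let $\nu_X(\mu)$ be the norm of the integral operator with kernel $|k|\mathbf 1(|\Delta|\le\mu)$, and put
\[
[X]=\sup_{\mu\ge a^2}\mu^{-1/2}\nu_X(\mu).
\]
Between the dyadic shells $a^2+|\cL_0|\sim\mu$ and $\sim\mu'$, the vertex has norm $\la\nu_X(C\max(\mu,\mu'))$. There are $O(\Lambda)$ shells, so
\begin{equation}\label{form}
\|Xu\|_-\la a^{-1}[X]\,\|u\|_+ .
\end{equation}
If $a^2+|\cL_0|$ is replaced in both norms by $\gamma+|\cL_0-iz|$, with $\gamma\ge a^2$ and $z$ real, the same proof gives (\ref{form}) with $\gamma^{-1/2}$ in place of $a^{-1}$. We call $X$ \emph{weak} if $[X]/a$ is small.

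\begin{lemma}\label{meas}
Let $\mu\ge a^2$. In (i) and (iii) we fix the total momentum $K$ of some legs, and measure the set on which $\sum E$ lies in a given interval of length $\mu$.
\begin{enumerate}
\item[(i)] For two legs the measure is $\lesssim(\mu/|\sin\frac K2|)^{1/2}$. The part where the velocities differ by at least $d$ has measure $\lesssim\mu/d$. For three or more legs the measure is $\lesssim\mu^{1/2}$.
\item[(ii)] For a $1\to2$ vertex with input $\kappa$, $\sin^2\!\kappa\,|\{|\Delta|\le\mu\}|\lesssim\mu$.
\item[(iii)] For three legs the measure is $\lesssim\mu\Lambda/|\sin K|$.
\item[(iv)] For a $1\to3$ vertex with input $\kappa$, and $\mu\le d\ll1$, the set where $|\Delta|\le\mu$ and one of the four momenta has $|\sin|\le d$ satisfies $\sin^2\!\kappa\,|\{\cdots\}|\lesssim\mu\Lambda d^{1/7}$.
\end{enumerate}
\end{lemma}

Up to a multiple of $\Delta$, the kernel (\ref{kern}) is proportional to $E_{\rm in}$, and equally to $E_{\rm out}$. For a pair, $|\sum E|\le4|\sin\frac K2|$, so the integral of $|\sum E|$ over the set in (i) is $\lesssim\mu^{1/2}$. Using this in Schur's test for the $2\to2$ vertex, and (ii), (iii) for the others, we obtain
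\begin{equation}\label{V34}
[V_3]\lesssim a,\qquad [V_4]\la b .
\end{equation}

\subsection*{Normal form}

Let $\zeta$ be smooth and even, with $\mathbf 1_{[-1/2,1/2]}\le\zeta\le\mathbf 1_{[-1,1]}$. Multiplying the kernels of $V_3,V_4$ by $\zeta(\Delta/\mu_0)$ defines $V_3^0,V_4^0$. Any part of these whose kernel is $O(a\delta^{-C}|\Delta|)$ is weak, since it has $\nu(\mu)\lesssim a\delta^{-C}\min(\mu,\mu_0)$.

Multiplying the kernels of $V_3+V_4$ by $(1-\zeta(\Delta/\mu_0))/(i\Delta)$ defines an even operator $Y$, with $\|Y\|\la a/\mu_0$ and $[\cL_0,Y]=V_3^0+V_4^0-V_3-V_4$. Let $\cY=1+Y+\frac12Y^2$. Collecting terms up to second order gives $\cL\cY=\cY\cL'+O(\beta^{5/2})$, where
\begin{gather*}
\cL'=\cL_0+S+V_3^0+V_4^0+R,\\
S+R=V_5+V_6+[V_3+V_4,Y]+\tfrac12[[\cL_0,Y],Y].
\end{gather*}
The commutators are sums of vertices, because their terms without contractions cancel. We let $S$ be the normal $1\to1$ vertex among them, and $R$ all the rest. Thus $S$ is a multiplier $-i\varsigma(\kappa)$, with $\varsigma$ real and odd and $|\varsigma^{(m)}|\lesssim a^2\mu_0^{-1-m}$. A dyadic decomposition in $\Delta$ and (\ref{V34}) give $|\varsigma|\la a^2$, that is, $[S]\la a$.

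\begin{lemma}\label{Rweak}
$R$ is weak.
\end{lemma}
\begin{proof}
The kernels of $R$ are odd, and they and their gradients are $O(k)$, $k=a^2\mu_0^{-2}$. It suffices to show that $\nu_R(\mu)\lesssim k\mu^{1/6}$, for then $[R]\lesssim a^{4/3}\mu_0^{-2}$. If one side of the vertex has at least three legs, or is a pair with $|\sin\frac K2|\ge\mu^{1/3}$, this follows from Lemma \ref{meas}(i) and Schur's test.

Otherwise each side is within $O(\mu^{1/3})$ of one of the configurations $(\kappa,-\kappa)$, $(0)$, $(\pi)$. For the vertex $\kappa\to\kappa+\pi$ this is forced by $|\Delta|\le\mu$. The reflection fixes these configurations up to the order of the legs. Hence the kernel vanishes on them, and is $O(k\mu^{1/3})$ nearby.
\end{proof}

\subsection*{The resolvent vector}

We regard a test function as an even function of $\kappa=k/2$, and thus as a Fourier multiplier. Put $N_f=\frac12\sum_j:\!y_j(fy)_j\!:$. Then $\ip{N_g}{N_f}=\frac1{2\pi}(g,f)$. Fix a test function $g$ and $\lambda>0$, let $\eta=\lambda b^2$, and define
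\[
h=\eta\int_0^\infty e^{-\eta t}e^{-t\cL}N_g\dd t,\qquad \Phi(u)=\ip h{\cY u}.
\]
We have $\|h\|\le\|N_g\|$ and
\begin{equation}\label{heq}
\ip h{(\eta-\cL)u}=\eta\ip{N_g}u .
\end{equation}

\begin{proposition}\label{apriori}
For vectors of low degree:
\begin{enumerate}
\item[(a)] $|\Phi(\cL'u)|\lesssim b^2\|u\|$, and $|\Phi(u)-\ip hu|\la a\mu_0^{-1}\|u\|$.
\item[(b)] $|\Phi(u)|\la a\|u\|_-$. Hence $|\Phi(Xu)|\la[X]\,\|u\|_+$ for every vertex $X$.
\item[(c)] Let $u$ have bounded degree, be invariant under even translations, and have momentum kernels $O(k)$. (The kernel of degree $p$ is the coefficient of $n^{1-p/2}:\!\hat y\cdots\hat y\!:$, with $\hat y$ the unitary Fourier transform.) If $u$ is odd, or is quadratic with total momentum $\pi$, then $|\Phi(u)|\la ka^{1/2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Item (a) follows from (\ref{heq}) and the bound on $Y$.

For (b), let $X=\cL'-\cL_0$, so that $[X]\la a$, and let $\mathcal G=(\gamma-\cL_0)^{-1}$. By (\ref{form}) we can choose $a^2\le\gamma\la a^2$ so that $X\mathcal G$ has norm at most $\frac12$ for $\|(\gamma+|\cL_0|)^{-1/2}\cdot\|$, on degrees up to that of $u$ plus $C\Lambda^2$. Let $w=\sum_{m<\Lambda^2}\mathcal G(X\mathcal G)^mu$. Then $(\gamma-\cL')w=u+\Oi\|u\|$ and $\|w\|\lesssim\gamma^{-1/2}\|u\|_-$. By (a), $|\Phi(u)|\lesssim\gamma\|w\|+\Oi\|u\|$.

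In (c), an odd $u$ has no component of degree $0$ or $1$, and no quadratic component with total momentum $0$. For all other components, the set $|\sum E|\le\mu$ has measure $\lesssim\mu^{1/2}$. Thus $\|u\|_-\lesssim ka^{-1/2}$.
\end{proof}

The collisions enter through the odd quartic vector
\begin{equation}\label{Fdef}
F_f=\tfrac12\sum_j(-1)^j(Dfy)_jH_3(y_j).
\end{equation}
It has total momentum $\pi$ and kernel $\pm\frac i4\sum_{l=1}^4\tilde f(\kappa_l)$, where $\tilde f(\kappa)=f(\kappa)\sin\kappa$.

\begin{lemma}\label{Qf}
For each test function $f$ there is an even polynomial $Q_f$, with $\|Q_f-N_f\|\lesssim a$, such that $\cL Q_f=bF_f+u+O(\beta^{5/2})$. Here $u$ is odd and as in Proposition \ref{apriori}(c), with $k=a^2$.
\end{lemma}
\begin{proof}
We have $\cL_0N_f=0$. From (\ref{gen}) and $\cL_0H_{m+1}(y_j)=(m+1)H_m(y_j)(Dy)_j$,
\begin{equation}\label{VN}
V_{m+2}N_f=\frac{A_m}{m+1}\sum_{j\text{ odd}}\Big[\cL_0\big((fy)_jH_{m+1}(y_j)\big)-(m+2)(Dfy)_jH_{m+1}(y_j)\Big].
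\end{equation}
The last product is Wick ordered, since $Df$ is antisymmetric. Its sum over odd $j$ splits into parts with total momentum $0$ and $\pi$, with kernels proportional to $\sum_l\tilde f(\kappa_l)$.

At total momentum $0$, the sum $\sum_lE(\kappa_l)$ equals $-8\prod_l\sin\frac{\kappa_l}2$ for three legs, and $8\prod_{l<m\le3}\sin\frac{\kappa_l+\kappa_m}2$ for four. As $\tilde f$ is an odd trigonometric polynomial, $\sum\tilde f$ vanishes with each factor, and the quotient is a trigonometric polynomial. Three legs with total momentum $\pi$ reduce to this case on shifting all momenta by $\pi$.

Thus $(V_3+V_4)N_f=\frac43A_2F_f+\cL_0Q'$, with $Q'$ an even sum of local polynomials of size $O(a)$. Take $Q_f=N_f-Q'$.
\end{proof}

\section{Phonons in a field of long sound waves}\label{s4}

Call a momentum \emph{soft} if it is within $\mu_1$ of $0$ or $\pi$, and \emph{hard} if $|\sin\kappa|\ge\delta$. The soft part of $y_j$ is $y^0(j)+(-1)^jy^\pi(j)$, where $y^0$ and $y^\pi$ have wave numbers $|q|\le\mu_1$. The group $e^{s\cL_0}$ turns $y^0(j)$ approximately into $y^0(j+2s)$, and $y^\pi(j)$ into $y^\pi(j-2s)$. So $y^\pi$ is sound travelling to the right. We write $\partial_q$ for the annihilation operator of a soft mode of either kind, and
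\[
\cD(u)^2=\sum_qq^2\|\partial_qu\|^2 .
\]

In this section a kernel has at most six numbered legs, none of them soft, and its values are functions of the soft variables. It represents the vector $\sum u(j_1,\dots,j_p):\!y_{j_1}\cdots y_{j_p}\!:$. Each of our norms of this vector is bounded by a constant times the same norm of the kernel.

Choose points $\kappa_\nu$ at spacing about $\sigma$, with $|\sin\kappa_\nu|\ge\delta/2$, and put $v_\nu=v(\kappa_\nu)$. Choose real cutoffs $m_\nu$, smooth on the scale $\sigma$ and supported within $\sigma$ of $\kappa_\nu$, such that $\sum m_\nu^2\le1$, with equality at hard momenta. The map $\iota$ attaches a label $\nu$ to each leg and multiplies by $m_\nu$. It is a contraction, and $\iota^*\iota=1$ on kernels with hard legs.

Let $X^0_\nu$ and $X^\pi_\nu$ be the primitives of $y^0$ and $y^\pi$ obtained by multiplying the modes $q\ne0$ by $\zeta(q(2-v_\nu)/\mu_0)/(iq)$ and $\zeta(q(2+v_\nu)/\mu_0)/(iq)$, respectively. On labelled kernels define
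\begin{gather*}
\Xi_\nu(j)=\tfrac32A_1\big[\cot\tfrac{\kappa_\nu}2\,X^0_\nu(j)+\tan\tfrac{\kappa_\nu}2\,X^\pi_\nu(j)\big],\qquad
\Gamma=\exp\Big(i\sum_l\Xi_{\nu_l}(j_l)\Big),\\
\cL_1=\cL_0+S,\qquad M=\Gamma\cL_1\Gamma^{-1},\qquad \cU(s)=\Gamma e^{s\cL_1}\Gamma^{-1}.
\end{gather*}
The group $\cU$ is unitary. We write $\Xi^s_\nu=e^{s\cL_1}\Xi_\nu$.

A labelled kernel is \emph{admissible} if, up to $\Oi$, it is a superposition of terms $e^{i\Theta}u$ with total weight bounded by a power of $1/\beta$. Here $\Theta$ is real and linear in the soft variables, with variance $\la1$. The kernel $u$ is deterministic, has norm one, and each of its legs has momentum within $2\sigma$ of its $\kappa_\nu$.

\begin{lemma}\label{prop}
Let $O$ be admissible and $0\le s\la a^{-2}$. Up to $\Oi$, the following hold for $\cU(s)O$. Its momenta are within $3\sigma$ of the $\kappa_\nu$. Each leg has been displaced by $v_\nu s+O(\sigma s+\mu_0^{-C})$. It is a superposition of deterministic kernels times phases $e^{i\Theta}$ with $\operatorname{Var}\Theta\la1$, and it has low degree.
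\end{lemma}
\begin{proof}
Outside an event of probability $\Oi$, the $m$-th differences of $\Xi_\nu$ are $O(\mu_1^m)$ for each $m\ge1$. As $\mu_1\ll\sigma$, repeated commutation with smooth multipliers shows that $\Gamma^{\pm1}$ changes momenta by less than $\sigma/4$, up to $\Oi$. We may therefore insert next to $e^{s\cL_1}$ a cutoff $\tilde m_\nu$ of width $O(\sigma)$. The displacement then follows by non-stationary phase, with $e^{-is\varsigma}$ treated as part of the amplitude.

A leg displaced from $j'$ to $j$ acquires the phase $\Xi_\nu(j)-\Xi_\nu^s(j')$. For soft modes, $E+\varsigma=\pm2q+O(|q|^3+a^2\mu_0^{-2}|q|)$. Integrating over $q$ gives
\begin{equation}\label{var}
\operatorname{Var}\big(X^{0}_\nu(j)-e^{s\cL_1}X^{0}_\nu(j')\big)\lesssim|j-j'-2s|+s^{1/3}+\mu_0^{-C},
\end{equation}
and the same for $X^\pi_\nu$ with $+2s$. Since $\cot^2\frac\kappa2\,(2-v)\le4$ and $\tan^2\frac\kappa2\,(2+v)\le4$, the phase has variance $\lesssim a^2s+1$. Finally, the degree of $e^{i\Theta}$ has a Poisson distribution with mean $\operatorname{Var}\Theta$.
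\end{proof}

\begin{lemma}\label{compare}
Consider labelled kernels of low degree with momenta within $3\sigma$ of the $\kappa_\nu$.
\begin{enumerate}
\item[(a)] $M=\cL_1+W+B$, where $W$ is a sum of vertices with $[W]\lesssim a$, and $\|B\|\la a^2\mu_1\delta^{-2}$.
\item[(b)] $(\cL_1+V_3^0)\iota^*-\iota^*M$ is a sum of weak vertices and an operator $B'$ with $\|B'u\|\la a\cD(u)+a^2\mu_1\delta^{-2}\|u\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
On a leg, $\cL_0$ acts as $-D$. The operator $e^{i\Xi}De^{-i\Xi}$ has the entries $\pm e^{i(\Xi(j)-\Xi(j\pm1))}$, which we expand to first order. The remainder goes into $B$, since the differences of $\Xi$ are soft fields of variance $\lesssim a^2\mu_1\delta^{-2}$. So do the terms due to $S$, which are $O(\beta^{5/2})$.

The linear term $W$ multiplies by a soft field at the position of the leg. Up to relative errors $O(\sigma\delta^{-2})$ in each mode, this field is
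\begin{equation}\label{W}
-i\big(\cL_0\Xi_\nu-v_\nu\Xi_\nu'\big)\approx-\tfrac32iA_1E(\kappa_\nu)\,(y^0-y^\pi),
\end{equation}
with the cutoffs $\zeta(q(2\mp v_\nu)/\mu_0)$. Emitting or absorbing the mode $q$ has $|\Delta|=|q|(2\mp v_\nu)(1+O(\sigma\delta^{-2}))$. As $2\mp v_\nu\ge\sin^2\kappa_\nu$, we get $[W]\lesssim a$.

For (b), drop a weak vertex so that the kernel of $V_3^0$ becomes $\mp\frac34iA_1E(\kappa)\zeta(\Delta/\mu_0)$, where $\kappa$ is the momentum of the single leg. If the other two momenta are $\kappa_1,\kappa_2$, with sum $K$, then
\[
|\Delta|=8\,|\sin\tfrac K2\sin\tfrac{\kappa_1}2\sin\tfrac{\kappa_2}2|\quad\text{or}\quad 8\,|\sin\tfrac K2\cos\tfrac{\kappa_1}2\cos\tfrac{\kappa_2}2|
\]
in the normal and the umklapp case. There are three possibilities for the inputs.

If all inputs are soft, then $|E(\kappa)|\lesssim\sum|q|$, and the contribution has norm $\la a\cD(u)$. If two legs merge and neither is soft, then $|E(\kappa)|\lesssim\delta^{-2}|\Delta|$, and the vertex is weak.

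Otherwise $|\Delta|\le\mu_0$ forces a non-soft leg to emit or absorb a soft mode $q$, changing its own momentum by $q$. The mode belongs to $y^0$ in the normal case and to $y^\pi$ in the umklapp case. There are two ways to choose the soft leg, so the kernel agrees with (\ref{W}) up to $O(a\sigma\delta^{-C})$. Commuting with $m_\nu$ adds an error $O(a\mu_1/\sigma)$. These errors are weak vertices, since $|\Delta|\gtrsim\delta^2|q|$. So is the omitted mode $q=0$, which has measure $1/n$.
\end{proof}

Define $\tn O=\sup_{z\in\mathbb R}\|(a^2+|\cL_0-iz|)^{-1/2}O\|$. For $a^{-2}\le\tau\la a^{-2}$, let $w_\tau(s)=\zeta(s/2\tau)$. This equals $1$ for $s\le\tau$ and $0$ for $s\ge2\tau$.

\begin{proposition}\label{corr}
(a) If $O$ is admissible, $z$ is real, and $w$ is a $C^1$ function on $[0,\infty)$ with compact support, then up to $\Oi$
\begin{equation}\label{smooth}
\Big\|\int_0^\infty we^{izs}\cU(s)O\dd s\Big\|\la a^{-1}\tn O\Big(|w(0)|+\int(|w'|+a^2|w|)\dd s\Big).
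\end{equation}
(b) Let $O$ have hard legs, with $\iota O$ admissible. Suppose that for some $k\le1$, all legs $l$, and all $|q|\le\mu_1$,
\begin{equation}\label{H}
\tn{e^{iqj_l}O}\la k,\qquad \sum_qq^2\tn{\partial_qO}^2\la a^2\mu_1\delta^{-C}.
\end{equation}
Put $G=\iota^*\int_0^\infty w_\tau\,\cU(s)\iota O\dd s$ and $O^\sharp=-\iota^*\int_0^\infty w_\tau'\,\cU(s)\iota O\dd s$. Then
\[
\|G\|_++a\|G\|+a^{-1}\|O^\sharp\|\la k,\qquad \cD(G)\la\mu_1^{1/2}\delta^{-C},
\]
and
\begin{equation}\label{step}
\Phi(O)=\Phi(O^\sharp)+\Phi(V_4^0G)+o(b).
\end{equation}
\end{proposition}
\begin{proof}
(a) Let $u=\int_0^\infty e^{(iz-\gamma)s}\cU(s)O\dd s$, with $\gamma\ge a^2$. Only $s\le\Lambda^2a^{-2}$ matters, so Lemma \ref{prop} applies, with a bound on the degree which is independent of $\gamma$. We have
\[
(\gamma-iz-\cL_0)u=O+(S+W+B)u .
\]
By Lemma \ref{compare}(a) and the shifted version of (\ref{form}), the last term can be absorbed on the left for a suitable $\gamma\la a^2$. This gives $\|u\|\la a^{-1}\tn O$. Inserting $O=(\gamma-iz-M)u$ in (\ref{smooth}) and integrating by parts proves (a).

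(b) Write $G=\iota^*\hat G$ and $O^\sharp=\iota^*\hat O$. By (a), $a\|\hat G\|+a^{-1}\|\hat O\|\la k$. Integration by parts gives $M\hat G=\hat O-\iota O$. Hence
\[
(\gamma-\cL_0)\hat G=\gamma\hat G+\iota O-\hat O+(S+W+B)\hat G,
\]
and the same absorption yields $\|\hat G\|_+\la k$.

Next let $\nabla_q=\Gamma\partial_q\Gamma^{-1}$. It differs from $\partial_q$ by a sum over legs of $e^{\pm iqj_l}$ times coefficients $O(a\delta^{-1}|q|^{-1}n^{-1/2})$. Moreover $\nabla_q\cU(s)=e^{iz_qs}\cU(s)\nabla_q$ for a real $z_q$. By (\ref{H}), $\sum q^2\tn{\nabla_q\iota O}^2\la a^2\mu_1\delta^{-C}$. Applying (a) to the admissible kernels $\nabla_q\iota O$, and then returning from $\nabla_q$ to $\partial_q$, gives $\cD(\hat G)\la\mu_1^{1/2}\delta^{-C}$.

By Lemmas \ref{Rweak} and \ref{compare}(b), $\cL'G$ equals $O^\sharp-O+V_4^0G$, plus weak vertices applied to $\hat G$, plus a vector whose norm is $a$ times a small quantity. By Proposition \ref{apriori}, these errors contribute $o(b)$ to $\Phi$, while $|\Phi(\cL'G)|\la b^2/a=o(b)$.
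\end{proof}

\section{Loss of memory}\label{s5}

We first show that nothing travels appreciably faster than sound.

\begin{lemma}\label{cone}
Let $\phi,\phi'$ be two equilibrium solutions, coupled so that they agree at time zero on an interval $J$ of length at most a power of $1/\beta$. Let $|t|\le\beta^{-3}$. Outside an event of probability $\Oi$, we have $\phi_j(t)-\phi'_j(t)=\Oi$ at all sites whose distance from $J^c$ exceeds $(2+\beta^{1/3})|t|+\beta^{-1}$.
\end{lemma}
\begin{proof}
By stationarity and Gaussian tails, we may assume that both solutions are bounded by $\Lambda$ near $J$ up to time $t$. Their difference solves $\dot\psi=D((1+u)\psi)$ with $|u|\lesssim a\Lambda^2$. Let $d(j)$ be the distance to $J^c$. The symmetric part of $e^{\vartheta d}De^{-\vartheta d}$ has norm at most $2\sinh\vartheta$. So, for $0<\vartheta\le1$, the quantity $m=\|e^{\vartheta d}\psi\|_{\ell^2(J)}$ obeys
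\[
|\dot m|\le(2\sinh\vartheta+Ca\Lambda^2)m+C\Lambda^3 .
\]
Take $\vartheta=\beta^{1/2}$.
\end{proof}

By resampling outside $J$, a local observable at time $t$ is thus a function of the initial data in its light cone, up to $\Oi$. The same proof, with $\ln r$ in place of $\Lambda$ and $\vartheta=1$, shows that data at distance $r\ge\beta^{-4}$ have influence $O(r^{-\infty})$. This constructs the infinite dynamics as a limit of rings, and shows that the sums over $i$ in Theorem \ref{main} converge. It also justifies our choice of a finite ring.

Now consider four momenta with $\sum\kappa_l=\pi$. Put $\Delta=\sum E(\kappa_l)$, and let $\mathcal M$ be the set where $\Delta=0$.

\begin{lemma}\label{surf}
The gradient of $\Delta$ does not vanish on $\mathcal M$. For $a^2\le\mu\le\delta$, the set where $|\Delta|\le\mu$ and one of $|\sin\kappa_l|$, $|v(\kappa_l)-v(\kappa_m)|$ is at most $4\delta$ has measure $\lesssim\mu\delta^{\vartheta}$, for some $\vartheta>0$. Finally, with $t_l=\tan\frac{\kappa_l}2$,
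\begin{equation}\label{charge}
\Big(\sum_lt_l\Big)^2=\sum_lt_l^2+4\pm\frac\Delta4\prod_l(1+t_l^2)^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
At a critical point all $\cos\kappa_l$ agree. Together with $\Delta=0$, this gives $\sum\kappa_l=0$, which is excluded. So $\mathcal M$ is a compact analytic surface. The function $\Delta$ does not vanish identically on any of the tori $\kappa_l\in\{0,\pi\}$ or $\kappa_l=\pm\kappa_m$, so these meet $\mathcal M$ in sets of dimension at most one. The measure bound follows, because the sublevel sets of a non-trivial analytic function obey a power law.

Let $\Pi(z)=\prod(z-t_l)=z^4-e_1z^3+e_2z^2-e_3z+e_4$. The condition $\sum\kappa_l=\pi$ says that $1-e_2+e_4=0$, so $\Pi(i)=i(e_1-e_3)$. Then
\[
\Delta=4\sum\frac{t_l}{1+t_l^2}=-4\operatorname{Re}\frac{\Pi'(i)}{\Pi(i)}=-\frac{8(e_2-2)}{e_1-e_3}.
\]
This is (\ref{charge}), since $e_1^2=\sum t_l^2+2e_2$.
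\end{proof}

Let $\chi$ be an even symmetric cutoff, smooth on the scale $\delta$, with $0\le\chi\le1$. It equals $1$ where all $|\sin\kappa_l|$ and all velocity differences exceed $4\delta$, and $0$ where one of them is below $2\delta$. Put
\[
O_1=\zeta(\Delta/\sigma)\,\chi\,F_f,\qquad \tau_1=a^{-2}\Lambda^2 .
\]
By Lemma \ref{surf}, $O_1$ satisfies (\ref{H}) with $k=1$. Let $G_1$ and $O_1^\sharp$ be given by Proposition \ref{corr} with $\tau=\tau_1$. The next result is the only place where irreversibility enters.

\begin{proposition}\label{fresh}
$\Phi(O_1^\sharp)=o(b)$.
\end{proposition}
\begin{proof}
By Proposition \ref{apriori}(a) it suffices to estimate $\ip h{O_1^\sharp}$. Up to $\Oi$,
\begin{equation}\label{Osharp}
O_1^\sharp=-\iota^*\Gamma\int w'_{\tau_1}(s)\,e^{s\cL_1}\tilde m\Big[e^{-i\sum_l\Xi^s_{\nu_l}(j_l)}\iota O_1\Big]\dd s,
\end{equation}
where now $e^{s\cL_1}\tilde m$ acts only on the four legs. The kernel in brackets is concentrated where all $j_l$ are within $\mu_0^{-1}$ of each other.

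For kernels $u_s$ with this support and these labels, we have, pointwise in the soft variables,
\begin{equation}\label{sq}
\Big\|\int e^{s\cL_1}\tilde m\,u_s\dd s\Big\|^2\lesssim\mu_0^{-C}\int\|u_s\|^2\dd s .
\end{equation}
Indeed, the velocities differ by at least $\delta$. By the displacement bound, the terms at $s$ and $s'$ are therefore orthogonal, up to $\Oi$, once $|s-s'|\ge\mu_0^{-C}$.

\medskip\noindent\emph{Isolating a sound wave.} Split (\ref{Osharp}) into pieces by fixing the four labels and restricting $(j_1,s)$ to a square of side $\ell$, with centre $(x,s_*)$. There are $O(\tau_1\ell^{-2}\sigma^{-4})$ pieces per site. Let $v_-$ be the smallest of the four $v_{\nu_l}$, and
\[
x^-=x-2s_*,\qquad x^+=x+v_-s_*-\sigma^{1/2}\tau_1 .
\]
After propagation, all legs of the piece lie to the right of $x^+$. Also $x^+-x^-\ge\frac12(2+v_-)\tau_1$, because $2+v_-\gtrsim\delta^2$. Let $\psi$ be smooth on the scale $\ell$, supported in $[x^-,x^+-4\ell]$, and equal to $1$ on $[x^-+\ell,x^+-5\ell]$. Put
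\[
\xi=\sum_j\psi(j)(-1)^jy_j,\qquad \theta=\tfrac32A_1\sum_l\tan\tfrac{\kappa_{\nu_l}}2 .
\]
Up to $\Oi$, $\xi$ is a soft variable.

In $\Xi^s_{\nu_l}(j_l)$ we replace $e^{s\cL_1}X^0_{\nu_l}(j_l)$ by $X^0_{\nu_l}(x+2s_*)$, and $e^{s\cL_1}X^\pi_{\nu_l}(j_l)$ by $X^\pi_{\nu_l}(x^+)-\xi$. By (\ref{var}), the phase changes by $O(a\delta^{-1}\ell^{1/2})$ in mean square. By (\ref{sq}), $O_1^\sharp$ changes in norm by $O(\mu_0^{-C}\tau_1^{-1/2}a\ell^{1/2})=o(b)$.

The piece now has the form $e^{i\theta\xi}u$. The phases left in $u$ are increments of $X^0$ and $X^\pi$ between points in $[x^+,x+5\tau_1]$. We restore the mode $q=0$ in these increments. This changes each piece by $O(\beta^{40})$, which is harmless because pieces at distance more than $C\tau_1$ are orthogonal. Then, up to $\Oi$, $u$ depends only on the sites in $[x^+-\ell,x+6\tau_1]$. It has mean zero, and $\E|u|^2\lesssim\mu_0^{-C}$ by (\ref{sq}). On $\{\max|y_j|\le\Lambda^2\}$ its Lipschitz constant is a power of $1/\beta$.

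The labels lie within $\sigma$ of a point with $|\Delta|\le\sigma$, and $2+v_-=4/(1+\max t_l^2)$. So (\ref{charge}) gives $\theta^2(2+v_-)\gtrsim a^2$. Hence
\begin{equation}\label{deph}
\E\,e^{i\theta\xi}=e^{-\frac12\theta^2\sum\psi^2}\le e^{-a^2\tau_1/C}=\Oi .
\end{equation}

\medskip\noindent\emph{Tracing it back.} In $h$ only times $t\le\Lambda^2/\eta$ matter. Fix such a $t$. The observable $e^{-t\cL}N_g$ is a sum of local, centred functions of $y(-t)$. By Lemma \ref{cone}, only those within distance $3t+C\tau_1$ of $x$ are correlated with the piece. Their sum $N'$ satisfies $(\E|N'|^4)^{1/4}\le\beta^{-1-o(1)}$.

By the same lemma, $u$ can be replaced by a function $u'$ of the variables $y_j(-t)$ with $j\ge x^+-2t-2\ell$ in a bounded interval. Here we used that $\beta^{1/3}t\ll\ell$.

We compare $\xi$ with
\[
\xi'=\sum_j\psi(j+2t)(-1)^jy_j(-t).
\]
Replacing $y_j$ by $\phi_j-\E\phi_j$ in either sum costs $O(a\tau_1^{1/2})$ in $L^4$. The equation of motion is $\dot\phi=D(\phi+\varrho)$, where at any fixed time the $\varrho_j$ are independent and of size $O(a)$. Constants do not contribute to $D(\phi+\varrho)$. After summation by parts, the $t$-derivative of the sum is therefore $O(a\ell^{-1/2}+\ell^{-3/2})$ in $L^4$. Thus $(\E|\xi-\xi'|^4)^{1/4}\le\beta^{-\epsilon/2-o(1)}$. Since $|\theta|\lesssim a/\delta$, H\"older's inequality gives
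\[
\big|\E[N'e^{i\theta\xi}u]-\E[N'e^{i\theta\xi'}u']\big|\lesssim\beta^{-\epsilon}\mu_0^{-C}.
\]

The variables $y_j(-t)$ are independent, and a gap of length $2\ell$ separates the sites of $\xi'$ from those of $u'$. A local term of $N'$ cannot meet both sets. If it misses $\xi'$, the expectation contains the factor (\ref{deph}). If it misses $u'$, it contains the factor $\E u'=\Oi$. Hence $\E[N'e^{i\theta\xi'}u']=\Oi$. Summing over the pieces gives a bound $\beta^{2-4\epsilon}=o(b)$.
\end{proof}

\section{Resolvent expansion (proof of Theorem \ref{main})}\label{s6}

Fix a test function $f$. The vector $YF_f$ is odd with kernels $O(a/\mu_0)$. So Proposition \ref{apriori} gives $\ip h{F_f}=\Phi(F_f)+o(b)$. Inserting $Q_f$ in (\ref{heq}) and using Lemma \ref{Qf}, we find
\begin{equation}\label{start}
\lambda\ip h{N_f}-b^{-1}\Phi(F_f)=\lambda\ip{N_g}{N_f}+o(1).
\end{equation}
We have to compute $\Phi(F_f)$ up to $o(b)$.

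\medskip\noindent\emph{First order.} Write $F_f=O_1+F'+F''$, with $F'=(1-\zeta(\Delta/\sigma))F_f$. Then $F'=\cL_0Q$ for an even $Q$ with kernel $O(1/\sigma)$. The vector $\cL'Q-F'$ is odd with kernels $O(a/\sigma)$, so $\Phi(F')=o(b)$ by Proposition \ref{apriori}(a),(c). By Lemma \ref{surf}, $\|F''\|_-$ is small, so $\Phi(F'')=o(b)$ as well. Now (\ref{step}) and Proposition \ref{fresh} give
\begin{equation}\label{first}
\Phi(F_f)=\Phi(V_4^0G_1)+o(b).
\end{equation}

Besides soft legs, $G_1$ has four hard legs whose velocities differ by at least $\delta$. The following parts of $V_4^0$ are weak on such a vector, and contribute $o(b)$.
\begin{itemize}
\item The $1\to3$ vertex when one of its four legs is not hard, and the $3\to1$ vertex when an input is soft. This follows from Lemma \ref{meas}(iv) with $d=\delta$.
\item The whole $2\to2$ vertex. Its inputs are both soft, or have velocities differing by $\gtrsim\delta^2$. In Schur's test, the integral over the outputs is $\lesssim b\mu^{1/2}$. By Lemma \ref{meas}(i), the integral over the inputs is $\lesssim b(\mu_1\mu)^{1/2}$ in the first case and $\lesssim b\mu\delta^{-2}$ in the second. Only $\mu\le\mu_0$ matters, so $[\,\cdot\,]\lesssim b\mu_1^{1/4}\delta^{-1}$.
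\end{itemize}
There remain $V^+G_1$ and $V^-G_1$. Here $V^+$ is the $1\to3$ vertex with all legs hard, and $V^-$ is the $3\to1$ vertex acting on three of the hard legs.

\medskip\noindent\emph{The term with six legs.} Let $O_2=V^+G_1$. By symmetry, we may represent it by a kernel in which $V^+$ acts on the fourth leg. By Lemma \ref{prop}, $\iota O_2$ is admissible.

The kernel of $V^+$ is $O(b|\sin\kappa|)$, where $\kappa$ is the input. Lemma \ref{meas}(iii) holds for arbitrary intervals, so $\tn{e^{iqj_l}V^+u}\la b\|u\|$ for $|q|\le\mu_1$. Taking $u=G_1$ and $u=\partial_qG_1$ shows that $O_2$ satisfies (\ref{H}) with $k=b/a$. We apply Proposition \ref{corr} with $\tau=\tau_2=\Lambda^{m}\tau_1$, where $m$ is fixed below. Calling the corrector $G_2$, we have $|\Phi(V_4^0G_2)|\la b\cdot b/a=o(b)$.

To estimate $O_2^\sharp$, split $w'_{\tau_2}$ by a smooth partition of unity into $O(\Lambda^m)$ functions supported in intervals of length $2\tau_1$. By unitarity of $\cU$, each interval can be shifted to the origin. Then (\ref{smooth}) bounds each of the resulting labelled kernels by $\Lambda^{C}b\,\Lambda^{-m}$, with $C$ independent of $m$.

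These kernels are almost orthogonal. Legs $1$ and $2$ started together in $O_1$ and were not touched by $V^+$. By Lemma \ref{prop}, the kernel belonging to an interval around $s$ is concentrated where
\[
\frac{j_1-j_2}{v_{\nu_1}-v_{\nu_2}}=s+O(\tau_1),
\]
since $\sigma\tau_2/\delta\ll\tau_1$. Hence $\|O_2^\sharp\|\lesssim\Lambda^{C-m/2}b$, which is $o(b)$ once $m>2C$. By (\ref{step}),
\begin{equation}\label{six}
\Phi(V^+G_1)=o(b).
\end{equation}

\medskip\noindent\emph{The collision term.} Let $s_0=\beta^{-1/4}$. In position space, $V^-$ has range $\mu_0^{-2}$, up to $\Oi$. For $s\ge s_0$ the legs of $\cU(s)\iota O_1$ are at distances $\gtrsim\delta s$, so these times do not contribute to $V^-G_1$. For $s\le s_0$, Lemma \ref{compare}(a) and Duhamel's formula allow us to replace $\cU(s)$ by $e^{s\cL_0}$, with an error $O(as_0\delta^{-C})$. Therefore
\[
V^-G_1=V^-\int_0^{s_0}e^{s\cL_0}O_1\dd s+o(b).
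\]
The main term is quadratic, with kernel $O(bs_0)$. Its part with total momentum $\pi$ contributes $o(b)$ to $\Phi$, by Proposition \ref{apriori}(c). Its part with total momentum $0$ is $N_{f_1}$, for an even function $f_1$ which we find by duality.

The adjoint of the $3\to1$ vertex is minus the $1\to3$ vertex. By (\ref{VN}), the umklapp part of the latter maps $N_{f'}$ to $\zeta(\Delta/\mu_0)\frac43A_2F_{f'}$, plus a kernel divisible by $\Delta$. All these kernels are imaginary and odd, so only the real part $\sin(s_0\Delta)/\Delta$ of the time integral survives. Fix the momentum at which $f'$ is evaluated. The other three velocities are distinct on the support of $O_1$. Thus we may replace the sums over these momenta by integrals, and $\sin(s_0\Delta)/\Delta$ by $\pi\delta(\Delta)$, with an error $O(\beta^{10})$. This gives $f_1=-\frac43A_2\,\cK_\chi f+O(\beta^{10})$, where
\[
\frac1{2\pi}(f',\cK_\chi f)=3\pi\int_{\sum\kappa_l=\pi}\delta(\Delta)\,\chi\,\Big(\sum_l\tilde f'(\kappa_l)\Big)\Big(\sum_l\tilde f(\kappa_l)\Big)\frac{\mathrm d^3\kappa}{(2\pi)^3},
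\]
and $\tilde f'=f'\sin$. The factor $3=4!\cdot\frac1{16}\cdot\frac nN$ comes from the kernel of (\ref{Fdef}).

Let $\cK$ denote this operator with $\chi=1$. On $\mathcal M$ we have $e_4=1$, in the notation of Lemma \ref{surf}. So, outside a null set, two of the $\sin\kappa_l$ are positive and two are negative. There are six such sign patterns. For each, the substitution $\kappa=\frac12(x,y,-z,-w)$ maps the integration region onto $U_-$, with Jacobian $\frac18$ and $\Delta=2\Omega$. Comparing with (\ref{LSform}),
\[
\frac1{2\pi}(f,\cK f)=\frac{3\pi}{(2\pi)^3}\cdot6\cdot\frac18\cdot\frac12\cdot4(f,\tilde Lf),\qquad\text{that is,}\qquad\cK=\frac9{8\pi}\tilde L .
\]
In particular, $\cK$ is bounded. Since $\chi\to1$ almost everywhere on $\mathcal M$, the Cauchy--Schwarz inequality and dominated convergence give $\cK_\chi f\to\cK f$ in $L^2(I)$. The function $\cK_\chi f$ varies on a scale much larger than $1/n$. So the same convergence holds in the lattice norm, after approximating $\cK f$ by test functions.

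\medskip\noindent\emph{Conclusion.} As $\frac43A_2/b\to1$, equations (\ref{start})--(\ref{six}) yield
\[
\ip h{\lambda N_f+N_{\cK_\chi f}}=\frac\lambda{2\pi}(g,f)+o(1).
\]
The functionals $f\mapsto\ip h{N_f}$ are uniformly bounded. Along a subsequence they converge to $\frac1{2\pi}(h_\infty,\cdot)$, with $h_\infty\in L^2(I)$. Then $(\lambda+\cK)h_\infty=\lambda g$, which determines $h_\infty$. Thus for every $\lambda>0$,
\[
\lim_{\beta\to0^+}\int_0^\infty e^{-\lambda t}\ip{N_g}{e^{t\cL/b^2}N_f}\dd t=\frac1{2\pi}\big(g,(\lambda+\cK)^{-1}f\big).
\]
For $f=g$, the left hand side is the Poisson integral of a symmetric spectral measure with total mass $\frac1{2\pi}(f,f)$. So these measures converge weakly, and their Fourier transforms converge locally uniformly to $\frac1{2\pi}(f,e^{-|t|\cK}f)$. The reflection shows that the correlation is symmetric in $f$ and $g$, and polarization gives the general case.

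By Lemma \ref{CF}, the centred sum $\sum_ie_f(i)$ is $N_f+O(a)$ in norm. Likewise $\sum_iJ_i=-2cTN_{\omega'}+O(a)$, where $\omega'=\frac12\cos\frac k2$ is a test function and $2c\to1$. Returning to the original unit of time multiplies $\cK$ by $128T^2$, and
\[
128T^2\cdot\frac9{8\pi}=\frac{(12T)^2}\pi .
\]
This proves Theorem \ref{main}. \hfill$\Box$

\appendix
\section{Elementary estimates}

\begin{proof}[Proof of Lemma \ref{CF}]
Let $w=\frac13a\phi^3+\frac14b\phi^4$ and $V_\theta=\frac12\phi^2+\theta w$, for $0\le\theta\le1$. Since $a^2\ll b$, we have $V_\theta''\ge\frac12$. The corresponding maps $\Psi_\theta$ are therefore uniformly Lipschitz \cite{Caf}. They solve $\partial_\theta\Psi_\theta=u_\theta(\Psi_\theta)$, where $u_\theta$ is the polynomially bounded solution of
\[
u'-V_\theta'u=w-\E_\theta w .
\]
By uniform convexity, solving this equation preserves polynomial bounds, uniformly in $\beta$. Differentiating it gives $|\partial_\theta^k\partial_\phi^lu_\theta|\lesssim a^{k+1}(1+|\phi|)^C$.

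At $\theta=0$ we have $u_0=-\frac a3(\phi^2+2)-\frac b4(\phi^3+3\phi)$, and $\partial_\theta u_\theta$ is a polynomial of degree five. Apply Taylor's formula in $\theta$ to $\ln\Psi'=\int_0^1u'_\theta(\Psi_\theta)\dd\theta$. Exponentiating gives the claims for $|y|\le a^{-\vartheta}$, with some $\vartheta>0$. For larger $|y|$ it suffices that $A$ and $A'$ are polynomially bounded. This follows from $A(y)=e^{y^2/2}\int_y^\infty V'(\Psi(z))e^{-z^2/2}\dd z$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{meas}]
As $\mu\gg1/n$, we may use Lebesgue measure. For a pair, $\sum E=4\sin\frac K2\cos\vartheta$, where $\vartheta$ is half the difference of the momenta. Its derivative in $\vartheta$ is the difference of the velocities. This gives (i) for two legs, and integrating over the remaining momenta gives the last claim.

In (ii), $|\Delta|\le\mu$ means $|\cos\vartheta\mp\cos\frac K2|\le\mu/|4\sin\frac K2|$. This set has measure $\lesssim\mu/\sin^2\frac K2$, and $|\sin\kappa|\le2|\sin\frac K2|$.

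For (iii), suppose that the gradient of $\sum E$ is at most $r$. Then $\kappa_1,\kappa_2=\pm\kappa_3+O(r')$, with $r'=r/\max(|\sin\kappa_3|,\sqrt r)$. So $K$ is within $O(r')$ of $\pm\kappa_3$ or $3\kappa_3$, which implies $r'\lesssim r/|\sin K|$. Hence such points lie in a bounded number of discs of radius $O(r/|\sin K|)$. The level curves are algebraic of bounded degree, so their length in these discs is $O(r/|\sin K|)$. By the coarea formula, each dyadic value of the gradient between $\mu$ and $1$ contributes $O(\mu/|\sin K|)$. The region where the gradient is below $\mu$ obeys the same bound.

For (iv), let $d'=d^{1/7}$. If $|\sin\kappa|\le d'$, use (iii). Otherwise, say, $|\sin\kappa_1|\le d$ and $|\sin\kappa_3|\gtrsim d'$. At fixed $\kappa_2$ we then have $|\partial\Delta/\partial\kappa_1|\gtrsim d'^2$, which confines $\kappa_1$ to a set of measure $\lesssim\mu/d'^2$. Moving $\kappa_1$ to $0$ or $\pi$ changes $\Delta$ by $O(d)$. By (i), $\kappa_2$ is therefore confined to a set of measure $\lesssim(d/d')^{1/2}$. The product is $\mu d^{1/7}$.
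\end{proof}

\end{document}
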